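\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\vep}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[The non-abelian cohomological equation]{Solving the non-abelian cohomological equation over interval exchanges: almost sure reducibility in degree zero}
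\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $A=(u\circ T)\,y\,u^{-1}$, where $T$ is an interval exchange transformation, $A$ is a piecewise smooth cocycle with values in a compact semisimple Lie group, and the unknowns are a continuous map $u$ and a step cocycle $y$. We prove that for almost every pair $(T,A)$, in the sense of prevalence, a solution exists if and only if the degree of $A$ is zero, and if and only if the skew product is ergodic. This is a non-abelian counterpart of the theorem of Marmi, Moussa and Yoccoz. It holds in every genus, and $A$ is not assumed to be close to a step cocycle. The proof needs no information on the Lyapunov exponents of renormalization on the representation variety.
\end{abstract}

\maketitle

\section{Introduction}

Let $\psi_\R$ be a locally Hamiltonian flow on a compact surface $M$, generated by a vector field $X$. The scalar cohomological equation $Xu=f$ is by now well understood. Forni \cite{Fo1,Fo2} found its global obstructions. Marmi, Moussa and Yoccoz \cite{MMY1} treated the corresponding equation over interval exchange transformations (IETs). They showed that, over almost every IET, a piecewise smooth real function whose derivative has mean zero is cohomologous to a step function. Fr\k{a}czek and Kim \cite{FK1,FK2} identified the local obstructions at saddles, allowed saddle loops, and determined the optimal regularity of solutions.

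As recalled in \cite{FK1}, a main reason for studying this equation is that it linearizes conjugacy problems. Here we treat one of those problems: the classification of extensions by a compact group. Over rotations this is the reducibility problem for quasi-periodic cocycles. Krikorian proved reducibility for almost every parameter in families close to constants \cite{Kr1}, and global density of reducibility for $SU(2)$ \cite{Kr2}; see \cite{Ka} for other groups and \cite{El} for non-reducible behaviour. Fr\k{a}czek \cite{Fr} introduced the degree of an $SU(2)$-cocycle, which was generalized in \cite{Ka,Ti}. In higher genus the closest work is that of Scheglov \cite{Sch1,Sch2}. He extended Rauzy--Veech induction to step cocycles in compact groups and proved that typical ones are weakly mixing. We know of no earlier reducibility theorem for smooth cocycles in non-abelian compact groups in higher genus.

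\subsection{Special representation and cocycles}
Throughout, $G$ is a compact connected semisimple Lie group with Lie algebra $\g$ and a bi-invariant metric. Fix an irreducible permutation $\pi$ on an alphabet $\cA$ with at least two letters. For $\lambda$ in the simplex $\Delta$ of lengths, let $T$ be the IET of $I=[0,1)$ exchanging the intervals $I_\alpha=[l_\alpha,l_\alpha+\lambda_\alpha)$. Put
\[
\cC^r=C^r([0,1],G)^\cA,\qquad \cX=G^\cA,\qquad V=\g^\cA,\qquad N=\dim V .
\]
An element $A\in\cC^r$ defines the cocycle $A(p)=A_\alpha((p-l_\alpha)/\lambda_\alpha)$, $p\in I_\alpha$, and the skew product $T_A(p,g)=(Tp,A(p)g)$. The points of $\cX$ are the \emph{step cocycles}. We call $A$ \emph{reducible} if there are $y\in\cX$ and a continuous $u:[0,1]\to G$ such that
\begin{equation}\label{eq:main}
A(p)=u(Tp)\,y(p)\,u(p)^{-1}\quad\text{for all }p\in I .
\end{equation}
Such cocycles arise from flows. If $f:M\to\g$ vanishes near the fixed points, then the equation $\dot g=f(\psi_tp)g$ lifts the flow on a minimal component, and its return map is of the form $T_A$. Equation \eqref{eq:main} says that the lift is conjugate to parallel transport for a flat connection.

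\subsection{The degree and typical cocycles}
Let $A^{(n)}(p)=A(T^{n-1}p)\cdots A(p)$ and $a=A^{-1}A'$. For $\phi:I\to\g$ put
\[
S_n\phi=\sum_{j<n}\Ad(A^{(j)})^{-1}\phi\circ T^j .
\]
Then $S_na=(A^{(n)})^{-1}(A^{(n)})'$. The \emph{degree} of $A$ is
\[
\deg A=\lim_{n\to\infty}\tfrac1n\|S_na\|_{L^1}=\inf_n\tfrac1n\|S_na\|_{L^1}.
\]
For a real cocycle the same formula gives the absolute value of the mean of the derivative.

We use the coordinates $x_\alpha=A_\alpha(0)$ and $\eta_\alpha=A_\alpha^{-1}A_\alpha'$, which identify $\cC^r$ with $\cX\times C^{r-1}([0,1],V)$. Let $P_j$ be the Chebyshev polynomials of $[0,1]$. Given any $\eta^\circ\in C^{r-1}([0,1],V)$, let $\mu$ be the law of
\[
\Big(x,\ \eta^\circ+\sum_{j\ge0}(j+1)^{-2r-2}\zeta_jP_j\Big),
\]
where $x$ has the Haar distribution $\vol$, the $\zeta_j$ are uniform in the unit cube of $V$, and all are independent. A property that holds $\mu$-almost surely for every $\eta^\circ$ is prevalent in the sense of \cite{HSY}.

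\subsection{Main results}

\begin{theorem}\label{thm1}
Let $r\ge3$, let $\eta^\circ$ be arbitrary, and let $\cY\subset\Delta\times\cX$ be a Borel set of full measure. For $\mathrm{Leb}\times\mu$-almost every $(\lambda,A)$ the following are equivalent:
\begin{itemize}
\item[(i)] $\deg A=0$;
\item[(ii)] $A$ is reducible;
\item[(iii)] \eqref{eq:main} has a continuous solution $u$ with $(\lambda,y)\in\cY$;
\item[(iv)] $T_A$ is ergodic.
\end{itemize}
\end{theorem}

Thus almost every ergodic smooth extension is conjugate to a locally constant one. By (iii), it inherits every conjugacy-invariant property of almost every step cocycle, such as the weak mixing of \cite{Sch1}. For smooth cocycles on the circle, by contrast, reducibility to a constant excludes ergodicity.

The second result shows that (i) is a robust condition. It involves the boundary data $b(A)$ defined in Section~\ref{sec:bd}, which are non-resonant for an open set of cocycles of full $\mu$-measure.

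\begin{theorem}\label{thm2}
For every compact set $\cB'$ of non-resonant boundary data there is $\delta>0$ with the following property. For almost every $\lambda$ and every $A\in\cC^2$ with $b(A)\in\cB'$, either $\deg A=0$ or $\deg A\ge\delta$.
\end{theorem}

The degree is upper semicontinuous in $A$ and is at most the total length of the paths $A_\alpha$. Hence the non-resonant cocycles of degree zero form an open set, which contains all those with $b(A)\in\cB'$ and length less than $\delta$.

\subsubsection*{Discussion of the scope}
Three questions are left open. We do not decide whether positive degree occurs with positive $\mu$-measure. We obtain a continuous, not a H\"older, solution. Finally, resonant boundary data lie in our exceptional set. These include the lifts described above when some saddle has no loop, since the holonomy around that saddle is then trivial.

\subsubsection*{Discussion of the proof}
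In degree zero, the renormalizations of $A$ form a pseudo-orbit with exponentially small errors for a volume preserving dynamics on $\cX$. We have to shadow it by a true orbit, as Ghazouani and Ulcigrai \cite{GU} did with affine maps in the theory of generalized IETs. Here the model dynamics is nonlinear, and its exponents are poorly understood (see \cite{FGLM} for special cases). Moreover, a given pseudo-orbit has no reason to be typical for any invariant measure, so Pesin theory does not apply.

Two observations replace hyperbolicity. First, a positive harmonic function on the Teichm\"uller disk gives a dichotomy with polynomial constants. The use of boundary behaviour on this disk goes back to Forni \cite{Fo1}. Second, shadowing can then fail only if a direction that was contracting stops contracting for a very long time. By a counting argument in the spirit of Kac's lemma, this is polynomially rare in any stationary system.

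\subsection{Structure of the paper}
In Section~\ref{sec:ren} we renormalize cocycles, prove Theorem~\ref{thm2}, and reduce \eqref{eq:main} to shadowing. In Section~\ref{sec:dich} we prove the dichotomy. In Section~\ref{sec:shad} we compare pseudo-orbits with true orbits. In Section~\ref{sec:glob} we prove Theorem~\ref{thm1}. The exceptional sets that occur are Boolean combinations of analytic sets, so they are measurable and we use Fubini's theorem freely.

\section{Renormalization of cocycles}\label{sec:ren}

\subsection{Boundary holonomy}\label{sec:bd}
Let $\Theta_\pi$ be the cone of suspension data. For $\tau\in\Theta_\pi$, let $M(\lambda,\tau)$ be the zippered rectangle surface and $\Sigma$ its set of marked points. The group $\pi_1(M\setminus\Sigma)$ is free on the loops that cross one rectangle vertically and close up along $I$. So $x\in\cX$ defines a flat $G$-bundle on $M\setminus\Sigma$.

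Turning around $\sigma\in\Sigma$ along the vertical sides of the rectangles, one meets a cycle of left and right ends of the intervals $I_\alpha$. Each end belongs to exactly one cycle \cite[Section 3]{MMY2}. Let $b_\sigma(A)$ be the conjugacy class of the ordered product along the cycle, in which a left end contributes $A_\alpha(0)$ and a right end contributes $A_\alpha(1)^{-1}$. For a step cocycle this is the holonomy around $\sigma$. Up to relabelling, $b(A)=(b_\sigma(A))_\sigma$ is invariant under Rauzy--Veech induction, because the two values of $A$ at a new cutting point cancel.

We call $b=(b_\sigma)$ \emph{non-resonant} if
\begin{itemize}
\item the centralizer of an element of each $b_\sigma$ is a maximal torus, and
\item there is no $0\ne\xi\in\g$ whose centralizer $G_\xi$ contains representatives of all the $b_\sigma$ with product in $[G_\xi,G_\xi]$.
\end{itemize}
The product of the boundary loops is a product of commutators. So if $b(x)$ is non-resonant, the $\Ad x_\alpha$ have no common non-zero fixed vector.

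There are finitely many conjugacy classes of groups $G_\xi$, and each has a non-trivial character. Hence resonant data form a closed null set. They also have $\mu$-probability zero. Indeed, near each parameter the map to $(A_\alpha(0),A_\alpha(1))_\alpha$ is a submersion in finitely many of the variables $x,\zeta_j$, by Weierstrass' theorem. So its law is absolutely continuous, and each of these values occurs exactly once in the words defining $b$.

By exhaustion, we may fix compact sets $\cB'\subset\operatorname{int}\cB$ of non-resonant data, invariant under relabelling, and assume that $b(A)\in\cB'$.

\subsection{An acceleration of the induction}
Avila, Gou\"ezel and Yoccoz \cite[Section 4]{AGY} induce Rauzy--Veech renormalization on a relatively compact simplex of lengths, over some permutation $\pi_*$ of the Rauzy class. They obtain a uniformly expanding Markov map with full branches and exponential tails, whose suspension data stay in a compact set. These properties persist when one induces on a cylinder and takes an iterate.

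Fix $\lambda_*$ in their simplex satisfying Keane's condition. Given a neighbourhood $U$ of $\lambda_*$ and a small $\rho_0>0$, we obtain a simplex $\Delta_*\subset U$ and, for almost every $\lambda$, induction intervals $I=I_0\supset I_1\supset\cdots$. Denote by $\lambda_k$ the normalized lengths at level $k$, and by $B_k$ the matrix from level $k$ to level $k+1$. Let $\|B_k\|$ be the sum of its entries. For $k\ge1$:
\begin{itemize}
\item[(R1)] The permutation is $\pi_*$, $\lambda_k\in\Delta_*$ and $\lambda_{k+1}=Q\lambda_k$. The map $Q$ is ergodic for a probability with density bounded above and below. The matrix $B_k$ is a positive matrix depending on $\lambda_k$, and $\|B_k\|$ has a finite moment of positive order. Also $\rho_k:=|I_{k+1}|/|I_k|\le\rho_0$.
\item[(R2)] Up to a null set, $\Delta$ is partitioned into simplices, the \emph{$k$-cylinders}. On each of them the Rauzy path up to level $k$ is constant, and $\lambda\mapsto\lambda_k$ is a projective map onto $\Delta_*$.
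\item[(R3)] The induced suspension data $\tau^{(k)}$ of any $\tau\in\Theta_\pi$ lie, projectively, in a fixed compact subset of $\Theta_{\pi_*}$.
\end{itemize}
In particular $\|B_k\|\asymp\rho_k^{-1}$, and return times to $I_k$ are $O(|I_k|^{-1})$. For almost every $\lambda$, the map $T$ is uniquely ergodic and satisfies Keane's condition, $k^{-1}\log|I_k|$ converges to a constant, and for large $k$
\begin{equation}\label{eq:dio}
\|B_k\|\le k^C,\qquad \dist(\lambda_k,\partial\Delta_*)\ge k^{-2}.
\end{equation}

Let $A_k=(x_k,\eta_k)$ be the cocycle induced on $I_k$. We write
\[
(x_{k+1},\eta_{k+1})=(F_k,H_k)(x_k,\eta_k).
\]
This is a smooth map of $\cX\times C^1([0,1],V)$. On bounded sets, its first two derivatives are $O(\|B_k\|^C)$. We have $H_k(x,0)=0$. The map $f_k=F_k(\cdot,0)$ is a composition of substitutions of the form $x_\beta\mapsto x_\alpha x_\beta$ or $x_\beta x_\alpha$, so it is a volume preserving diffeomorphism \cite{Sch2}. A sequence with $y_{k+1}=f_k(y_k)$ is a \emph{true orbit}. The compact set $\cK=\{x:b(x)\in\cB\}$, formed with $\pi_*$, is invariant under $f_k$ for $k\geq1$.

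\subsection{Decay of the non-constant part}
We will use twice the following standard remark.

\begin{lemma}\label{lem:jump}
Let $T$ satisfy Keane's condition, and let $u$ be a uniform limit of right-continuous step functions. Suppose that the jumps of $u$ at $p$ and at $Tp$ have the same size whenever $p$ is interior to some $I_\alpha$. Then $u$ is continuous.
\end{lemma}
\begin{proof}
One half of the orbit of any $p\in(0,1)$ avoids the endpoints $l_\alpha$. So a jump at $p$ produces infinitely many jumps of the same size, which is impossible.
\end{proof}

\begin{lemma}\label{lem:L1}
There are $n$, $\kappa>0$ and a neighbourhood $U$ of $\lambda_*$ with the following property. If the lengths lie in $U$, the cocycle is $x\in\cK$, and $\phi$ is constant on each $I_\alpha$, then $\|S_n\phi\|_{L^1}\le(1-\kappa)n\|\phi\|_{L^1}$.
\end{lemma}
\begin{proof}
The quantity $2^{-j}\|S_{2^j}\phi\|_{L^1}$ is non-increasing in $j$. By compactness and continuity, it suffices to show that it is not constant when the lengths are $\lambda_*$ and $\phi\neq0$. If it were constant, then for almost every $p$ all the vectors $\Ad(x^{(j)}(p))^{-1}\phi(T^jp)$ would be non-negative multiples of one unit vector $\nu(p)$. By minimality, a non-zero term occurs within a bounded time. So $\nu$ is a step function, and $\nu(Tp)=\Ad(x(p))\nu(p)$. By Lemma~\ref{lem:jump}, $\nu$ is constant. This contradicts non-resonance.
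\end{proof}

Put $\ell(\eta)=\sum_\alpha\int_0^1|\eta_\alpha|$ and $v(\eta)=|\eta'|_\infty$, so that $|\eta|_\infty\le C(\ell(\eta)+v(\eta))$. Up to rescaling, $\eta_k$ is the sum $S_qa$ over a return time $q$. The derivative of this sum consists of $q$ terms that are linear in $a'$ and $O(q^2)$ commutators. Therefore, for $k'\ge k\ge1$,
\begin{equation}\label{eq:uv}
|\eta_{k'}|_\infty\le C|\eta_k|_\infty,\qquad v(\eta_{k+1})\le C\big(\rho_kv(\eta_k)+|\eta_k|_\infty^2\big).
\end{equation}
The sum $S_qa$ differs from $\frac1nS_q(S_na)$ by at most $2n|a|_\infty$. Integrating over $I_k$ gives
\begin{equation}\label{eq:ell}
\ell(\eta_k)\le\tfrac1n\|S_na\|_{L^1}+2n|I_k|\,|a|_\infty .
\end{equation}
Conversely, cutting $S_na$ into returns to $I_k$ shows that $\deg A\le\ell(\eta_k)$. Thus $\ell(\eta_k)\to\deg A$.

Now take $n$ and $U$ from Lemma~\ref{lem:L1}. Apply \eqref{eq:ell} between levels $k$ and $k+1$, and compare $A_k$ with $x_k$ and $\eta_k$ with its mean. If $x_k\in\cK$, we get
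\[
\ell(\eta_{k+1})\le(1-\kappa)\ell(\eta_k)+C\big(v(\eta_k)+\rho_k|\eta_k|_\infty+|\eta_k|_\infty^2\big).
\]
These constants do not depend on $\rho_0$. Use the norm $\|\eta\|=\ell(\eta)+C_*v(\eta)$ on $C^1([0,1],V)$, with $C_*$ large, and then choose $\rho_0$ small. We obtain $\theta<1$ such that
\begin{equation}\label{eq:contr}
\|H_k(x,\eta)\|\le\theta\|\eta\|+C\|\eta\|^2\qquad\text{for }x\in\cK,\ k\ge1 .
\end{equation}
This fixes the acceleration. From now on $c\in(0,1/2)$ denotes a small constant with $e^{-c}>\theta$. It depends only on $\cB$ and will be decreased finitely many times.

\begin{proof}[Proof of Theorem~\ref{thm2}]
By unique ergodicity of the map induced on $I_k$, we have $\limsup_{k'}|\eta_{k'}|_\infty\le C\ell(\eta_k)$. With \eqref{eq:uv}, this gives $\limsup\|\eta_k\|\le C(\deg A+(\deg A)^2)$. Moreover, $b(x_k)$ lies within $C\|\eta_k\|$ of $b(A)\in\cB'$, so $x_k\in\cK$ whenever $\|\eta_k\|$ is small. If $\deg A$ is small enough, \eqref{eq:contr} therefore applies at all large levels and gives
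\begin{equation}\label{eq:decay}
\|\eta_k\|\le e^{-ck}\quad\text{for all large }k .
\end{equation}
In particular $\deg A=0$.
\end{proof}

Suppose that \eqref{eq:decay} holds. Let $p\in I_k$, and let $j$ be at most its return time. The orbit segment of $p$ of length $j$ splits into at most $\|B_l\|$ returns to $I_l$ for each $l<k$. Hence
\begin{equation}\label{eq:partial}
|S_ja(p)|\le C\sum_{l<k}\frac{\|\eta_l\|}{|I_{l+1}|}\le C_A\frac{e^{-ck}}{|I_k|}.
\end{equation}

\subsection{From shadowing to conjugacy}

\begin{lemma}\label{lem:conj}
Suppose that $\deg A=0$, and that the true orbit of $y\in\cX$ satisfies $\sum_k\|B_k\|\dist(x_k,y_k)<\infty$. Then \eqref{eq:main} has a continuous solution. Conversely, every reducible $A\in\cC^2$ has degree zero.
\end{lemma}
\begin{proof}
We follow the scheme of \cite{MMY1,MMY2}. Put $u(T^n0)=A^{(n)}(0)y^{(n)}(0)^{-1}$, so that \eqref{eq:main} holds on the forward orbit of $0$. If $T^n0\in I_k$, this orbit segment consists of at most $\|B_l\|$ returns to $I_l$ for each $l\ge k$. By bi-invariance of the metric,
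\[
\dist(u(T^n0),1)\le C\sum_{l\ge k}\|B_l\|\big(\dist(x_l,y_l)+\|\eta_l\|\big),
\]
which tends to $0$ as $k\to\infty$.

On a floor of a tower of level $k$, we have $u(T^jp)=A^{(j)}(p)u(p)y^{(j)}(p)^{-1}$ with $p$ in the base. The factor $y^{(j)}$ is constant there, and $A^{(j)}$ oscillates by $O(e^{-ck})$, by \eqref{eq:partial}. So the oscillation of $u$ on floors tends to zero uniformly. Hence $u$ extends to a uniform limit of step functions that satisfies \eqref{eq:main}. By Lemma~\ref{lem:jump} it is continuous.

Conversely, if $A$ is reducible, the oscillation of the paths forming $A_k$ tends to zero. These paths are bounded in $C^2$ by \eqref{eq:uv}, so $\ell(\eta_k)\to0$.
\end{proof}

\section{Local analysis around step cocycles}\label{sec:dich}

We identify the tangent spaces of $\cX$ with $V$ by left translation. If $D_k$ are linear maps of $V$, we write $D_{s,n}=D_{n-1}\cdots D_s$.

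\begin{definition}\label{def:control}
An \emph{$m$-control} for $(\lambda,A)$ consists of invertible linear maps $D_k$ and subspaces $E_k\subset V$ with $D_kE_k=E_{k+1}$, such that for all $m\le k$ and $m\le s\le n$
\begin{gather*}
\|\eta_k\|\le e^{-ck},\qquad\|D_k-Df_k(x_k)\|\le e^{-ck},\\
\|(D_{s,n}|_{E_s})^{-1}\|\le n^{C_0},\qquad\|\bar D_{s,n}\|\le n^{C_0}.
\end{gather*}
Here $\bar D_{s,n}:V/E_s\to V/E_n$ is the induced map.
\end{definition}

\begin{proposition}\label{prop:control}
There are $c$ and $C_0$, depending only on $\cB$, with the following property. For every $A\in\cC^2$ with $b(A)\in\cB'$, and almost every $\lambda$ for which $\deg A=0$, the pair $(\lambda,A)$ has a $k_0$-control for some $k_0$.
\end{proposition}

\subsection{A positive harmonic function}
For $x\in\cK$, the space $V$ is the space of $1$-cocycles of $\pi_1(M\setminus\Sigma)$ with values in the flat bundle $\g_x$. It contains the coboundaries $\cO_x\simeq\g$ and the parabolic cocycles $Z_x=\ker Db(x)$. Since $\g_x$ has no invariant vector, Poincar\'e duality shows that $b$ is a submersion at $x$. So these spaces depend smoothly on $x$.

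The quotient $W_x=Z_x/\cO_x$ is the parabolic cohomology, that is, the image of $H^1_c$ in $H^1$. It carries the symplectic intersection form $\Omega$ \cite{GHJW}. The map $f_k$ only changes the basis of the fundamental group, so $Df_k$ preserves $\cO$, $Z$ and $\Omega$. Along true orbits in $\cK$, the maps induced on $\cO$ and on $V/Z$ are uniformly bounded, together with their inverses. This is because $f_k$ commutes with simultaneous conjugation and preserves $b$ up to relabelling.

Let $\mathsf x,\mathsf y$ be the flat coordinates of $M(\lambda,\tau)$. For $z$ in the upper half-plane, give this surface the complex structure of $d\mathsf x+z\,d\mathsf y$, with Hodge star $*_z$. Let $\mathcal H$ be the real Hilbert space of $L^2$ one-forms with values in $\g_x$. Put
\[
\Omega(\phi,\phi')=\int\langle\phi\wedge\phi'\rangle,\qquad\|\phi\|_z^2=\Omega(\phi,*_z\phi).
\]
Let $\mathcal E$ be the closure of the differentials of compactly supported sections. Its $\Omega$-annihilator is the space of closed forms in $\mathcal H$. We use the fact that the quotient of the latter by $\mathcal E$ is $W_x$ \cite{Zu}. All quotients are given the quotient norms, still denoted by $\|\cdot\|_z$.

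\begin{lemma}\label{lem:harm}
If $L\subset W_x$ is Lagrangian and $w\in W_x/L$, then $z\mapsto\|w\|_z^2$ is harmonic.
\end{lemma}
\begin{proof}
Let $\hat L\subset\mathcal H$ be the preimage of $L$. It equals its own annihilator, so $\mathcal H=\hat L\oplus*_z\hat L$ orthogonally. Write a fixed representative of $w$ as $\phi=\phi_1+\phi_2$ accordingly. Then $\|w\|_z=\|\phi_2\|_z$.

The complexification of $\mathcal H$ is the direct sum of that of $\hat L$ and of the space of multiples of $d\mathsf x+z\,d\mathsf y$. The component $\phi_z$ of $\phi$ in the second summand is holomorphic in $z$, and it equals $\phi_2+i*_z\phi_2$. Since $\phi_1$ and $*_z\phi_2$ lie in $\hat L$, we get $\operatorname{Im}\Omega(\phi,\phi_z)=\|\phi_2\|_z^2$.
\end{proof}

When $x\in\cK$ and $(\lambda,\tau)$ vary in a compact set, the norm $\|\cdot\|_i$ on $W_x$ is uniformly equivalent to the Euclidean one. The upper bound follows by choosing compactly supported representatives locally continuously in the parameters. The lower bound follows from it by duality under $\Omega$.

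\subsection{Lines of length vectors}
Fix $\tau\in\Theta_\pi$ and consider the lengths $\lambda+t\tau$, $t\in\R$. The area is constant along this line, and we normalize it to be $1$. By Fubini's theorem, it suffices to prove Proposition~\ref{prop:control} for almost every $t$ on almost every such line.

A \emph{$k$-segment} $J$ is the set of $t$ for which the lengths lie projectively in a given $k$-cylinder. For $t\in J$, put $\varrho=|I_k(t)|$ and $\tau_k=\varrho\tau^{(k)}$. By (R3) and the normalization of the area, $\tau_k$ lies in a fixed compact subset of $\Theta_{\pi_*}$. In particular it has entries of both signs. At $t'\in J$, the lengths of level $k$ are $\varrho(\lambda_k+(t'-t)\varrho^{-2}\tau_k)$. Hence $|I_k|\asymp\varrho$ on $J$, and
\begin{equation}\label{eq:seg}
C^{-1}\varrho^2\dist(\lambda_k,\partial\Delta_*)\le|J|\le C\varrho^2 .
\end{equation}

\begin{lemma}\label{lem:max}
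Let $J$ be a $k$-segment, $x\in\cK$, and $L\subset W_x$ a Lagrangian subspace. For $t\in J$, let $R(t)$ be the supremum over $n\ge k$ of the norm of the map induced on $W_x/L$ by $D(f_{n-1}\circ\dots\circ f_k)(x)$. Then $\int_JR\,dt\le C\varrho^2$.
\end{lemma}
\begin{proof}
At $z=t+i|I_n(t)|^2$, the surface is a rescaled copy of $M(\lambda_n,\tau_n)$. So the Euclidean norm at level $n$ is equivalent to $\|\cdot\|_z$.

Fix $t_0\in J$ and $z_0=t_0+i\varrho^2$. Take a basis $(w_j)$ of $W_x/L$ that is orthonormal at $z_0$. By Lemma~\ref{lem:harm}, $h(z)=\sum_j\|w_j\|_z^2$ is positive and harmonic. We have $h(z_0)\le N$ and
\[
R(t)^2\le C\sup_{0<y\le C\varrho^2}h(t+iy).
\]
The weak type maximal inequality for positive harmonic functions gives $|\{t\in J:R(t)>K\}|\le C\varrho^2K^{-2}$. Now integrate in $K$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:control}]
\textbf{Step 1. Freezing on a segment.}
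If $\deg A=0$ at a typical $t$, then $\|\eta_k\|$ is small at some level for all nearby parameters. By \eqref{eq:contr}, the bounds \eqref{eq:decay} and \eqref{eq:partial} then hold uniformly on a segment $J_0\ni t$, at all levels that are defined. We work inside one of these countably many segments.

Let $J\subset J_0$ be a $k$-segment. Each component of $x_k(t)$ is a product $A^{(q)}(p_0)$ along an orbit $p_j(t)$, with $q\le C/\varrho$. We have $|\dot p_0|\le C/\varrho$ and $\dot p_{j+1}-\dot p_j=O(1)$. The logarithmic derivative of the product with respect to $t$ is
\[
\sum_{j<q}\Ad(A^{(j)})^{-1}a(p_j)\,\big(\dot p_j+O(1)\big).
\]
By summation by parts and \eqref{eq:partial}, this is $O(e^{-ck}\varrho^{-2})$. In view of \eqref{eq:seg}, $x_k(t)$ stays within $O(e^{-ck})$ of its value $x_J\in\cK$ at the midpoint of $J$.

\textbf{Step 2. A piecewise true orbit.}
Call a $k$-segment $J$, and the level $k$ for $t\in J$, \emph{long} if $|J|\ge c_1\sup_J|I_k|^2$. If $c_1$ is small, then by \eqref{eq:seg} and the ergodic theorem long levels have positive frequency. Fix a small $\beta>0$ and a large $k_0$. Let $k_1$ be the first long level after $k_0$, and let $k_{l+1}$ be the first long level after $(1+\beta)k_l$.

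Between levels $k_l$ and $k_{l+1}$, let $\hat x_k$ be the true orbit of $x_J$, where $J$ is the $k_l$-segment containing $t$. Put $D_k=Df_k(\hat x_k)$. Choose a flag $\cO\subset E\subset Z$ at level $k_1$ with $E/\cO$ Lagrangian, and transport it.

At level $k_{l+1}$, let $J'$ be the new segment. If the old orbit ends farther than $e^{-ck_{l+1}/2}$ from $x_{J'}$, we stop the construction. Otherwise we compose the last map $D_k$ with a linear map within $O(e^{-ck_{l+1}/2})$ of the identity that carries our flag to a flag of the same kind at $x_{J'}$. All data at level $k$ are then constant on $k$-segments.

For typical $t$ and large $k_0$, we have $k_{l+1}\le(1+2\beta)k_l$. The product of the Lipschitz constants of the maps $f_k$ over such a window is at most $e^{C\beta k_l}$. By Step~1, if $\beta$ is small, then $\dist(x_k,\hat x_k)\le e^{-2ck/3}$ throughout the window. So the construction never stops, and the first two conditions of Definition~\ref{def:control} hold with a smaller $c$.

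\textbf{Step 3. The polynomial bounds.}
Fix a starting level $s$. Let $R_0,R_1,\dots$ be the largest norms of the maps induced on $Z/E$, first from $s$ up to the next level $k_l$, and then over each successive window. Set them equal to zero once the construction has stopped.

By Lemma~\ref{lem:max}, each $R_w$ with $w\ge1$ has conditional mean at most $C$, given the segment at the start of its window. On $s$-segments with $|J|\ge s^{-3}\varrho^2$, the mean of $R_0$ is at most $Cs^3$. By \eqref{eq:dio} and \eqref{eq:seg}, a typical $t$ lies in such a segment for all large $s$. Markov's inequality and the Borel--Cantelli lemma give, for almost every $t$, all large $s$ and all $w$,
\[
R_0R_1\cdots R_w\le s^5(2C)^w .
\]
There are $O(\log n)$ windows before level $n$, and each junction costs a bounded factor. So the map induced by $D_{s,n}$ on $Z/E$ has norm at most $n^C$.

Within a window, $\Omega$ identifies $E/\cO$ with the dual of $Z/E$. Hence the inverse of the map induced on $E/\cO$ satisfies the same bound. On $\cO$ and $V/Z$, each window costs a bounded factor. Finally, an off-diagonal block of $(D_{s,n}|_{E_s})^{-1}$ or of $\bar D_{s,n}$ is a sum of at most $n$ terms. Each is a product of two of the maps just estimated and of one step, which is polynomially bounded by \eqref{eq:dio}. This completes the proof.
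\end{proof}

\section{Local analysis of shadowing}\label{sec:shad}

In this section $\lambda$ is fixed and typical.

\subsection{Stages and stalling}
Put $\vep=1/100$. Given a large constant $C_1$, integers $i_0\ge1$ and $\Lambda\ge2$, and a starting level $m$, define
\[
\omega_i=(1+\vep)^i\,\frac{cm}{10},\qquad
j_i=\begin{cases}\Lambda^im&\text{if }0\le i\le i_0,\\ \lfloor e^{\omega_i/C_1}\rfloor&\text{if }i>i_0.\end{cases}
\]
Put $\omega(k)=\omega_i$ for $j_i\le k<j_{i+1}$. The constant $C_1$ depends only on $\cB$, and $i_0$ is chosen in Section~\ref{sec:glob}. We always take $m$ large in terms of these constants, of $\Lambda$ and of $\lambda$. Then $(j_i)$ is increasing and $\omega(k)\le ck/10$. By the choice of $C_1$, we also have
\begin{equation}\label{eq:poly}
j_{i+1}^{\,C}\le e^{\vep^3\omega_i}\quad\text{for all }i\ge0,
\end{equation}
for each of the finitely many exponents $C=C(\cB)$ that occur below.

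Given a control, a \emph{covector} is a sequence $\varphi_k\in(V/E_k)^*$ with $\varphi_k=\varphi_{k+1}\circ\bar D_{k,k+1}$. It satisfies
\begin{equation}\label{eq:mono}
|\varphi_s|\le n^{C_0}|\varphi_n|\quad\text{for }s\le n .
\end{equation}
We say that the control \emph{stalls at stage $i\ge1$} if some covector satisfies
\begin{equation}\label{eq:stall}
|\varphi_{j_i}|>e^{\vep^2\omega_i}|\varphi_{j_{i-1}}|\quad\text{and}\quad|\varphi_{j_{i+1}}|\le e^{2\vep\omega_i}|\varphi_{j_i}| .
\end{equation}

\begin{lemma}\label{lem:early}
Given a $k_0$-control, there are $\Lambda$ and infinitely many $m$ for which it does not stall at any of the stages $1,\dots,i_0$.
\end{lemma}
\begin{proof}
Let $\sigma_1(n)\le\sigma_2(n)\le\cdots$ be the singular values of $\varphi_{k_0}\mapsto\varphi_n$. They lie between $n^{-C_0}$ and $e^{Cn}$ for large $n$. The upper bound holds because $Df_k$ has determinant $\pm1$, so that $\|D_k^{-1}\|\le\|B_k\|^C$.

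Let $\nu$ be the number of indices $l$ with $\liminf n^{-1}\log\sigma_l(n)=0$. There is $\gamma>0$ such that, for large $n$, every space of covectors of dimension $\nu+1$ contains a non-zero element with $|\varphi_n|\ge e^{\gamma n}|\varphi_{k_0}|$. Take $\Lambda>(C+2)/\gamma$.

By the definition of $\nu$ and by \eqref{eq:mono}, there are a sequence $m\to\infty$ and spaces $P$ of covectors of dimension $\nu$ such that
\[
|\psi_k|=e^{o(m)}|\psi_{k_0}|\quad\text{for }\psi\in P,\ k_0\le k\le\Lambda^{i_0+1}m .
\]
Suppose that \eqref{eq:stall} holds for some $i\le i_0$, with $|\varphi_{j_i}|=1$. If $\psi\in P$ and $|\psi_{j_i}|\ge1/2$, then $|(\varphi-\psi)_{j_{i-1}}|\ge e^{-o(m)}$. By \eqref{eq:mono} the same holds at level $j_i$. So $\varphi_{j_i}$ is at distance at least $e^{-o(m)}$ from $P$.

Moreover, $|\varphi_{\Lambda j_i}|\le e^{j_i}$ by \eqref{eq:poly}--\eqref{eq:stall}. Hence every element of $P\oplus\R\varphi$ grows by a factor of at most $e^{(C+1)j_i+o(m)}$ from level $k_0$ to level $\Lambda j_i$. This contradicts the choice of $\Lambda$.
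\end{proof}

For finite sequences in $V$, put $\|w\|_\vartheta=\max_ke^{\vartheta\omega(k)}|w_k|$ and $(\cL w)_k=w_{k+1}-D_kw_k$.

\begin{lemma}\label{lem:inverse}
Suppose that an $m$-control does not stall at the stages $1,\dots,i-1$. Then, on sequences indexed by $[m,j_{i+1}]$, the operator $\cL$ has a linear right inverse $\Gamma$ with $\|\Gamma e\|_1\le\|e\|_{3/2}$.
\end{lemma}
\begin{proof}
Let $1\le l<i$, and suppose that $|\varphi_{j_{l+1}}|\le e^{2\vep\omega_l}|\varphi_{j_l}|$. As there is no stalling at stage $l$,
\[
|\varphi_{j_l}|\le e^{\vep^2\omega_l}|\varphi_{j_{l-1}}|\le e^{2\vep\omega_{l-1}}|\varphi_{j_{l-1}}| .
\]
So the argument can be repeated at all earlier stages. Since $\vep^2\sum_{l'\le l}\omega_{l'}\le2\vep\omega_l$, every covector satisfies
\[
|\varphi_{j_l}|^2\le e^{4\vep\omega_l}|\varphi_m|^2+e^{-4\vep\omega_l}|\varphi_{j_{l+1}}|^2 .
\]
By duality, each $\xi\in V/E_{j_l}$ has a decomposition $\xi=\xi'+\xi''$, linear in $\xi$, such that
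\begin{equation}\label{eq:split}
|\bar D_{m,j_l}^{-1}\xi'|\le e^{2\vep\omega_l}|\xi|,\qquad|\bar D_{j_l,j_{l+1}}\xi''|\le e^{-2\vep\omega_l}|\xi| .
\end{equation}

Let $\|e\|_{3/2}\le1$. We first solve $\cL w=e$ modulo $E$. Start with $\xi_0=0$. On $[j_l,j_{l+1}]$, solve forwards from the initial value $\xi_l''$, and call the final value $\xi_{l+1}$. For $l=0$ and $l=i$ we take $\xi_l''=\xi_l$. By \eqref{eq:poly} and \eqref{eq:split}, for $l<i$,
\[
|\xi_{l+1}|\le e^{-2\vep\omega_l}|\xi_l|+e^{-1.49\omega_l}.
\]
By induction, $|\xi_l|\le e^{-1.4\omega_l}$ for $l\le i$.

Remove the jump at each $j_l$ by subtracting, on $[m,j_l)$, the homogeneous solution through $\xi_l'$. By \eqref{eq:split}, this solution has size at most $k^{C_0}e^{-1.38\omega_l}$ at level $k\le j_l$. This bound at $k=j_l$ also controls $\xi_l''$. The resulting solution modulo $E$ is therefore bounded by $e^{-1.3\omega(k)}$.

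Lift it orthogonally to $V$. The remaining error at step $k$ lies in $E_{k+1}$ and has size at most $e^{-1.29\omega(k)}$. Remove it by solving backwards in $E$ from level $j_{i+1}$. The correction at level $k$ is at most
\[
\sum_{n\ge k}(n+1)^{C_0}e^{-1.29\omega(n)}\le e^{-1.2\omega(k)}.
\]
All these operations are linear in $e$.
\end{proof}

\subsection{Comparison of volumes}
An \emph{$m$-slice} is a $C^1$ map $h:\cX\to C^1([0,1],V)$ with $\|h\|\le2e^{-cm}$ and $\|Dh\|\le2e^{-cm}$. Given $h$ and $x\in\cX$, the \emph{pseudo-orbit} of $x$ is the sequence $(x_k)_{k\ge m}$ obtained by renormalizing $(x_m,\eta_m)=(x,h(x))$. A true orbit $(y_k)_{k\ge m}$ \emph{shadows it through stage $i$} if
\[
\dist(x_k,y_k)\le e^{-\omega(k)}\quad\text{for }m\le k\le j_{i+1}.
\]

\begin{proposition}\label{prop:vol}
Let $h$ be an $m$-slice and $S\subset\cX$. Suppose that for each $x\in S$, the pair $(x,h(x))$ equals $A_m$ for some $A$ with $b(A)\in\cB'$ that has an $m$-control with no stalling at the stages $1,\dots,i-1$. Let $Y_i(S)$ be the set of points $y_m$ whose true orbit shadows the pseudo-orbit of some point of $S$ through stage $i$. Then $\vol S\le C\vol Y_i(S)$, where $C$ depends only on $\cX$.
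\end{proposition}
\begin{proof}
Fix $x\in S$. Write nearby sequences as $x_k\exp w_k$ with $\|w\|_1\le1$. They lie in $\cK$. Define
\[
\eta_m(w)=h(x_m\exp w_m),\qquad\eta_{k+1}(w)=H_k(x_k\exp w_k,\eta_k(w)).
\]
By \eqref{eq:contr}, $\|\eta_k(w)\|\le2e^{-ck}$. At these points we have
\[
\|\partial_\eta H_k\|\le\theta+k^Ce^{-ck},\qquad\|\partial_xH_k\|\le k^Ce^{-ck}.
\]
So the derivative of $w\mapsto\eta_k(w)$ has norm at most $k^Ce^{-ck}$. For $\iota=0,1$ put
\[
\mathcal N^\iota_k(w)=\log\big(x_{k+1}^{-1}F_k(x_k\exp w_k,\iota\,\eta_k(w))\big)-D_kw_k,
\]
and let $\Sigma^\iota=\{w:\cL w=\mathcal N^\iota(w)\}$. Then $\Sigma^0$ consists of true orbits, and $\Sigma^1$ consists of pseudo-orbits of the slice. With derivatives measured in $\|\cdot\|_1$,
\[
|\mathcal N^\iota_k|+\|D\mathcal N^\iota_k\|\le k^C\big(e^{-2\omega(k)}+e^{-ck}\big)\le e^{-1.9\omega(k)}.
\]

Consider $\Psi^\iota=\mathrm{id}-\Gamma\mathcal N^\iota$. Each $D\mathcal N^\iota_k$ has rank at most $N$. By Lemma~\ref{lem:inverse}, the nuclear norm of $\Gamma D\mathcal N^\iota$ is at most $N\sum_ke^{-0.4\omega(k)}$. This tends to zero as $m\to\infty$, uniformly in $i$. So $\Psi^\iota$ is within $1/100$ of the identity in $C^1$, and $1/2\le\det D\Psi^\iota\le2$.

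Since $\cL\Psi^\iota=\cL-\mathcal N^\iota$, the map $\Psi^\iota$ sends $\Sigma^\iota$ into $\ker\cL$. The coordinate changes
\[
w\mapsto(w_m,\cL w-\mathcal N^\iota(w))\quad\text{and}\quad w\mapsto(w_m,\cL w)
\]
are triangular with Jacobian one, because $\mathcal N^\iota_k$ depends only on $w_m,\dots,w_k$. In these coordinates $\Psi^\iota$ preserves the second component. Therefore, if $\Sigma^\iota$ and $\ker\cL$ are both parametrized by their initial values, the Jacobian of $\Psi^\iota:\Sigma^\iota\to\ker\cL$ is $\det D\Psi^\iota$.

The space $\ker\cL$ is linear of dimension $N$. So its balls of radii $1$ and $1/20$ have comparable volumes, and we obtain
\begin{equation}\label{eq:balls}
\mathrm{Leb}\{w_m:w\in\Sigma^1,\ \|w\|_1\le\tfrac12\}\le C\,\mathrm{Leb}\{w_m:w\in\Sigma^0,\ \|w\|_1\le\tfrac1{10}\}.
\end{equation}

Now choose a maximal subset of $S$ whose pseudo-orbits are $\frac12$-separated in the metric $\max_ke^{\omega(k)}\dist(x_k,x_k')$. For the points of this subset, the sets on the left of \eqref{eq:balls} correspond to a cover of $S$. The sets on the right correspond to disjoint subsets of $Y_i(S)$. Summing proves the proposition.
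\end{proof}

\subsection{Stalling is rare}
For an invertible linear map $D$ of $V$ with singular values $\sigma_l$, and for $\omega>0$, put
\[
\Phi(D)=\sum_l\min\{\log^+(1/\sigma_l),\,3\vep\omega\}\in[0,3N\vep\omega].
\]

\begin{lemma}\label{lem:kac}
Let $D'_k$ be any stationary sequence of invertible linear maps of $V$, and let $1\le j\le n/2$. The event
\begin{equation}\label{eq:event}
\Phi(D'_{s,K})\le\Phi(D'_{0,K})-\vep^2\omega/2\quad\text{whenever }j\le s\le n/2\le K\le n
\end{equation}
has probability at most $Cj/n$, where $C$ depends only on $N$.
\end{lemma}
\begin{proof}
Consider the times $s\in[0,n/2]$ for which the event holds for the sequence shifted by $s$. If $s$ is such a time and $s+j\le s'\le n/2$, then
\[
\Phi(D'_{s',n})\le\Phi(D'_{s,n})-\vep^2\omega/2 .
\]
So at most $1+6N/\vep$ of these times can be $j$-separated. Their total number is then at most $(1+6N/\vep)j$. Now take expectations.
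\end{proof}

\begin{lemma}\label{lem:transfer}
Suppose that an $m$-control stalls at a stage $i>i_0$, and that a true orbit $(y_k)$ shadows $(x_k)$ through stage $i$. Then the sequence $D'_k=Df_k(y_k)$, with the origin of time moved to $j_{i-1}$, satisfies \eqref{eq:event} with
\[
\omega=\omega_i,\qquad j=j_i-j_{i-1},\qquad n=j_{i+1}-j_{i-1}.
\]
\end{lemma}
\begin{proof}
We keep the original time index. Write $R$ for any factor of the form $j_{i+1}^{C}$, so that $\log R\le\vep^3\omega$. Let $j_{i-1}\le s\le K\le j_{i+1}$.

\textbf{Step 1. The quotient maps.}
On the space of covectors, consider the quadratic form
\[
q_s(\varphi)=|\varphi_s|^2+e^{-6\vep\omega}|\varphi_K|^2 .
\]
Let $\det q_s$ be its determinant relative to $|\varphi_K|^2$. The singular values of $\bar D_{s,K}$ are at most $R$, so
\[
\Phi(\bar D_{s,K})=-\tfrac12\log\det q_s+O(\log R).
\]
Let $s\ge j_i$. By \eqref{eq:mono}, $q_{j_{i-1}}\le Rq_s$. For the covector in \eqref{eq:stall}, we have the better bound $q_{j_{i-1}}(\varphi)\le Re^{-2\vep^2\omega}q_s(\varphi)$. Hence
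\[
\Phi(\bar D_{s,K})\le\Phi(\bar D_{j_{i-1},K})-\vep^2\omega+O(\log R).
\]

\textbf{Step 2. The full maps.}
In the splittings $E_k\oplus E_k^\perp$, write $D_k$ as a triangular matrix with off-diagonal block $\Xi_k$. Then $D_{s,K}$ is the product of $D_{s,K}|_{E_s}\oplus\bar D_{s,K}$ and a unipotent matrix. The off-diagonal block of the latter is
\[
\sum_{s\le k<K}(D_{s,k+1}|_{E_s})^{-1}\,\Xi_k\,\bar D_{s,k},
\]
which has norm at most $R$. The singular values on $E_s$ are at least $1/R$. So $\Phi(D_{s,K})=\Phi(\bar D_{s,K})+O(\log R)$.

\textbf{Step 3. The perturbation.}
On $[s,K]$, we can solve forwards modulo $E$ and backwards in $E$. This gives a right inverse of $\cL$ of norm at most $R$ in the supremum norm. It also shows that every $w\in\ker\cL$ satisfies $\sup_k|w_k|\le R(|w_s|+|w_K|)$.

Now $\|D'_k-D_k\|\le e^{-0.9\omega}$ on this interval. So every solution $w'$ of $w'_{k+1}=D'_kw'_k$ is within $e^{-0.8\omega}(|w'_s|+|w'_K|)$ of an element of $\ker\cL$. The graphs of $D'_{s,K}$ and $D_{s,K}$ are therefore within $e^{-\omega/2}$ of each other in the Grassmannian of $V\times V$.

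The numbers $\sigma_l(1+\sigma_l^2)^{-1/2}$ are the singular values of the projection of the graph to the second factor. So they too differ by $O(e^{-\omega/2})$. Since $\Phi$ is truncated at $3\vep\omega$, we get $\Phi(D'_{s,K})=\Phi(D_{s,K})+O(1)$. The three steps together give \eqref{eq:event}.
\end{proof}

The map $(\lambda_k,y_k)\mapsto(\lambda_{k+1},y_{k+1})$ preserves the product of the invariant measure of $Q$ with $\vol$. For $i>i_0$ we have $j/n\le Ce^{-\vep\omega_i/C_1}$. Apply Lemma~\ref{lem:kac}, Markov's inequality, and the Borel--Cantelli lemma over all pairs $(m,i)$. We conclude that for almost every $\lambda$, every $\Lambda$, all large $m$ and all $i>i_0$,
\begin{equation}\label{eq:rare}
\vol\{y_m:\text{the conclusion of Lemma~\ref{lem:transfer} holds}\}\le e^{-\vep\omega_i/(2C_1)}.
\end{equation}

\section{Global properties}\label{sec:glob}

\subsection{Transition from local to global results}
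The next lemma is the only place where we use the precise form of $\mu$, and the hypothesis $r\ge3$.

\begin{lemma}\label{lem:slice}
There is $C_2$, depending only on $\cB$ and $r$, such that the following holds for almost every $\lambda$ and all large $m$. If $\mathcal S$ is a measurable set of cocycles with $\|\eta_m\|\le e^{-cm}$, then
\[
\mu(\mathcal S)\le e^{C_2m}\sup_h\ \vol\{x\in\cX:(x,h(x))=A_m\text{ for some }A\in\mathcal S\},
\]
where $h$ runs over all $m$-slices.
\end{lemma}
\begin{proof}
Let $\mathcal R(A)=(x_m,\eta_m)$. As a map of $\cX\times C^1([0,1],V)$, its first two derivatives are bounded by $e^{Cm}$ near the support of $\mu$.

\textbf{Step 1. Moving $x_m$ without moving $\eta_m$.}
The variation $A\exp(s\phi)$ changes $A_m$, to first order, by the sum $S_q\phi$ over the return time $q$. We claim that any function of class $C^3$ on the closed intervals of level $m$ equals $S_q\phi$ for some $\phi\in C^3([0,1],V)$. Moreover, $\phi$ depends linearly on the function, and its norm is larger by a factor of at most $e^{Cm}$.

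First multiply the function, on each base, by a cut-off equal to $0$ on the left half and to $1$ on the right quarter. If the right end of the base is not the end of some $I_\alpha$, extend the result in $C^3$ to the left quarter of the adjacent floor. The sum of these pieces has the required value of $S_q$ on the right quarter of each base.

Next, every tower has a floor whose left end is some $l_\alpha$. Transport the remaining discrepancy to that floor, applying $\Ad A^{(j)}$, and extend it by zero. This is of class $C^3$ on each $I_\alpha$. All floors have length at least $e^{-Cm}$, so the claim follows.

Apply the claim to $\Ad(A_m^{-1})\xi_\alpha$, where $\xi\in V$. The resulting variation multiplies $A_m$ on the left by $\exp(s\xi)$, to first order. So it moves $x_m$ in the direction $\xi$, in the right trivialization, and it does not move $\eta_m$. The corresponding variation of $\eta$ is $\phi'+[\eta,\phi]$, which has $C^2$ norm at most $e^{Cm}|\xi|$.

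\textbf{Step 2. Finitely many parameters.}
By Jackson's theorem, this variation can be approximated in $C^1$ within $e^{Cm}n^{-1}|\xi|$ by polynomials of degree at most $n$. Take $n=\lfloor e^{C'm}\rfloor$ with $C'$ large, and condition on all $\zeta_j$ with $j>n$. Cover $\cX$ by finitely many coordinate cubes. The remaining parameters then have a bounded density on a cube of dimension $n'=N(n+2)$.

At each point of this cube, we have found a linear map $\Upsilon:V\to\R^{n'}$ with
\[
\|\Upsilon\|\le e^{Cm},\qquad\|D\mathcal R\,\Upsilon\xi-(\xi,0)\|\le e^{-2m}|\xi| .
\]

\textbf{Step 3. Slicing.}
Divide the cube into small cubes of side about $\varsigma=e^{-C''m}$, with $C''$ large. In each small cube that meets $\mathcal S$, use the map $\Upsilon$ of one point of $\mathcal S$, and foliate by affine planes parallel to its image.

The bound on the second derivative of $\mathcal R$ shows that the last inequality persists, up to a constant factor, on a ball in each plane that is much larger than the small cube. On that ball, $\xi\mapsto x_m$ is a diffeomorphism onto its image with bounded distortion. Also $\eta_m$ is a function of $x_m$ there, with derivative $O(e^{-2m})$. By a cut-off, its restriction to the small cube extends to an $m$-slice.

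So the $N$-dimensional measure of $\mathcal S$ in each plane, within the small cube, is at most $e^{Cm}$ times the supremum in the statement. The projection of a small cube along $\Upsilon(V)$ has volume at most $(n')^N\varsigma^{n'-N}$. By Fubini's theorem, the proportion of $\mathcal S$ in the small cube is at most $e^{Cm}(n'/\varsigma)^N$ times that supremum. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
We begin with the main implication (i)$\Rightarrow$(iii). By Section~\ref{sec:bd}, we may assume that $b(A)\in\cB'$. By Proposition~\ref{prop:control} and Fubini's theorem, for almost every $\lambda$, $\mu$-almost every such $A$ of degree zero has a control. Fix such a $\lambda$ for which \eqref{eq:rare} and Lemma~\ref{lem:slice} hold, and for which the fibre $\cY_\lambda$ has full volume.

\textbf{Step 1. Almost surely there is no stalling.}
Fix $\Lambda$. For $i>i_0$, let $\mathcal S_{m,i}$ be the set of cocycles that have an $m$-control whose first stalling stage is $i$. Combine Lemma~\ref{lem:slice}, Proposition~\ref{prop:vol}, Lemma~\ref{lem:transfer} and \eqref{eq:rare}. For large $m$ this gives
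\[
\mu(\mathcal S_{m,i})\le C\exp\Big(C_2m-\frac{\vep c\,(1+\vep)^i}{20\,C_1}\,m\Big).
\]
The constants $c$, $C_1$ and $C_2$ depend on neither $i_0$ nor $\Lambda$. So we can choose $i_0$ such that $\sum_{i>i_0}\mu(\mathcal S_{m,i})\le e^{-m}$ for large $m$.

By the Borel--Cantelli lemma, for every $\Lambda$, almost every $A$ lies in $\bigcup_{i>i_0}\mathcal S_{m,i}$ for only finitely many $m$. Lemma~\ref{lem:early} excludes stalling at the stages $i\le i_0$ for some $\Lambda$ and infinitely many $m$. Hence almost every $A$ of degree zero has, for some $\Lambda$ and arbitrarily large $m$, an $m$-control that never stalls.

\textbf{Step 2. Shadowing by a typical orbit.}
Fix $\Lambda$ and a large $m$. Let $\mathcal S$ be the set of cocycles that have an $m$-control that never stalls, but are not shadowed through all stages by the true orbit of any $y\in\cY_\lambda$. Suppose that $\mu(\mathcal S)>0$, and replace $\mathcal S$ by a Borel subset of positive measure.

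By Lemma~\ref{lem:slice}, there are an $m$-slice $h$ and a compact set $S\subset\cX$ of positive volume such that each $(x,h(x))$, $x\in S$, equals $A_m$ for some $A\in\mathcal S$. The sets $Y_i(S)$ are compact and decreasing. By Proposition~\ref{prop:vol}, their volumes are bounded below. So their intersection has positive volume.

The maps $f_k$ preserve volume, so this intersection contains a point $y_m$ that comes from some $y\in\cY_\lambda$. By compactness of $S$, the orbit of $y$ shadows one and the same point of $S$ through all stages. This contradicts the definition of $\mathcal S$.

\textbf{Step 3. Conclusion.}
By Steps 1 and 2, for almost every $A$ of degree zero there is $y\in\cY_\lambda$ such that
\[
\dist(x_k,y_k)\le e^{-\omega(k)}\le k^{-C_1/2}\quad\text{for all large }k .
\]
By \eqref{eq:dio} and Lemma~\ref{lem:conj}, equation \eqref{eq:main} has a continuous solution with this $y$. This proves (i)$\Rightarrow$(iii).

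The implication (iii)$\Rightarrow$(ii) is trivial, and (ii)$\Rightarrow$(i) is part of Lemma~\ref{lem:conj}. By Lemma~\ref{lem:erg} below, $T_y$ is ergodic for almost every $(\lambda,y)$. Applying (i)$\Rightarrow$(iii) to this set of full measure gives (i)$\Rightarrow$(iv).

For (iv)$\Rightarrow$(i) we argue as in \cite{Fr}. By von Neumann's theorem, $n^{-1}S_na$ converges in $L^2$ to a function $\xi$ with $\xi\circ T=\Ad(A)\xi$ and $\|\xi\|_{L^1}=\deg A$. The function $(p,g)\mapsto\Ad(g^{-1})\xi(p)$ is $T_A$-invariant. Since $G$ is semisimple, it is constant only if $\xi=0$.
\end{proof}

\appendix
\section{Ergodicity of typical step cocycles}
For IETs that are not rotations, the next lemma follows from \cite{Sch1}. We include a short proof for all irreducible permutations, using the method of Veech \cite{Ve}.

\begin{lemma}\label{lem:erg}
For almost every $(\lambda,y)\in\Delta\times\cX$, the map $T_y$ is ergodic.
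\end{lemma}
\begin{proof}
Suppose that $T$ is ergodic and $T_y$ is not. Then there are a non-trivial irreducible unitary representation $\varpi$ of $G$ and a measurable unit vector function $\phi$ with $\phi\circ T=\varpi(y)\phi$.

For almost every $\lambda$, there is a sequence of levels $k$ along which $\|B_{k-2}\|$ and $\|B_{k-1}\|$ are bounded. As $\rho_0$ is small, $I_k$ is contained in one exchanged interval of level $k-1$. The iterates of $I_k$ in the corresponding tower are disjoint intervals. Since $B_{k-2}$ is positive, their total length is bounded below.

The function $\phi$ has the same mean oscillation on all these iterates, because each $y^{(j)}$ is constant on $I_k$. Approximating $\phi$ in $L^1$ by continuous functions, we see that this oscillation tends to zero.

The lengths $\lambda_k$ lie in a compact set. So the equation induced on $I_k$ shows that, along our sequence, $y_k$ approaches the closed set of tuples that have a common fixed unit vector under $\varpi$. This set has volume zero, because almost every pair of elements generates a dense subgroup of $G$. The sequence of levels depends only on $\lambda$, and $y\mapsto y_k$ preserves volume. So this happens only for a null set of $y$. There are countably many $\varpi$, and the lemma follows.
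\end{proof}

\begin{thebibliography}{MMY2}
\bibitem[AGY]{AGY} A. Avila, S. Gou\"ezel, J.-C. Yoccoz, \emph{Exponential mixing for the Teichm\"uller flow}, Publ. Math. IH\'ES 104 (2006).
\bibitem[El]{El} L. H. Eliasson, \emph{Ergodic skew-systems on $\mathbb T^d\times SO(3,\R)$}, Ergodic Theory Dynam. Systems 22 (2002).
\bibitem[Fo1]{Fo1} G. Forni, \emph{Solutions of the cohomological equation for area-preserving flows on compact surfaces of higher genus}, Ann. of Math. 146 (1997).
\bibitem[Fo2]{Fo2} G. Forni, \emph{Sobolev regularity of solutions of the cohomological equation}, Ergodic Theory Dynam. Systems 41 (2021).
\bibitem[FGLM]{FGLM} G. Forni, W. M. Goldman, S. Lawton, C. Matheus, \emph{Infinitesimal random dynamics of certain Veech groups on $SU(2)$-character varieties}, arXiv:2605.11298.
\bibitem[Fr]{Fr} K. Fr\k{a}czek, \emph{On cocycles with values in the group $SU(2)$}, Monatsh. Math. 131 (2000).
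\bibitem[FK1]{FK1} K. Fr\k{a}czek, M. Kim, \emph{Solving the cohomological equation for locally Hamiltonian flows, part I -- local obstructions}, arXiv:2305.16884.
\bibitem[FK2]{FK2} K. Fr\k{a}czek, M. Kim, \emph{Solving the cohomological equation for locally Hamiltonian flows, part II -- global obstructions}, arXiv preprint, 2023.
\bibitem[GU]{GU} S. Ghazouani, C. Ulcigrai, \emph{A priori bounds for GIETs, affine shadows and rigidity of foliations in genus two}, Publ. Math. IH\'ES 138 (2023).
\bibitem[GHJW]{GHJW} K. Guruprasad, J. Huebschmann, L. Jeffrey, A. Weinstein, \emph{Group systems, groupoids, and moduli spaces of parabolic bundles}, Duke Math. J. 89 (1997).
\bibitem[HSY]{HSY} B. Hunt, T. Sauer, J. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992).
\bibitem[Ka]{Ka} N. Karaliolios, \emph{Global aspects of the reducibility of quasiperiodic cocycles in semisimple compact Lie groups}, arXiv:1505.04562.
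\bibitem[Kr1]{Kr1} R. Krikorian, \emph{R\'eductibilit\'e des syst\`emes produits-crois\'es \`a valeurs dans des groupes compacts}, Ast\'erisque 259 (1999).
\bibitem[Kr2]{Kr2} R. Krikorian, \emph{Global density of reducible quasi-periodic cocycles on $\mathbb T^1\times SU(2)$}, Ann. of Math. 154 (2001).
\bibitem[MMY1]{MMY1} S. Marmi, P. Moussa, J.-C. Yoccoz, \emph{The cohomological equation for Roth-type interval exchange maps}, J. Amer. Math. Soc. 18 (2005).
\bibitem[MMY2]{MMY2} S. Marmi, P. Moussa, J.-C. Yoccoz, \emph{Linearization of generalized interval exchange maps}, Ann. of Math. 176 (2012).
\bibitem[Sch1]{Sch1} D. Scheglov, \emph{Weak mixing for compact Lie extensions of interval exchange transformations}, arXiv:1910.03015.
\bibitem[Sch2]{Sch2} D. Scheglov, \emph{Nonabelian Rauzy--Veech renormalization}, arXiv:2001.00110.
\bibitem[Ti]{Ti} R. Tiedra de Aldecoa, \emph{Degree, mixing, and absolutely continuous spectrum of cocycles with values in compact Lie groups}, arXiv:1605.04198.
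\bibitem[Ve]{Ve} W. A. Veech, \emph{The metric theory of interval exchange transformations I. Generic spectral properties}, Amer. J. Math. 106 (1984).
\bibitem[Zu]{Zu} S. Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. 109 (1979).
\end{thebibliography}

\end{document}
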